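\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem{coro}[lm]{Corollary}
\newtheorem{teo}[lm]{Theorem}
\theoremstyle{definition}
\newtheorem{oss}[lm]{Remark}
\newtheorem{defi}[lm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\step}[1]{\vskip.2cm\noindent{\bf #1}}

\title[Flat phase transitions in periodic media]{Rigidity of flat phase transitions\\ in periodic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
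We consider entire minimizers of the Allen--Cahn energy in a periodic medium with measurable coefficients, in any dimension. If one blow-down of a minimizer is a half-space, we prove that its interface lies within a universal distance of a hyperplane, and that the minimizer is strictly monotone under all lattice translations transversal to this hyperplane. This is the periodic counterpart of Savin's flatness theorem. The argument iterates a discrete differentiation along the lattice and needs no regularity of the effective surface tension.
\end{abstract}

\maketitle

\begin{center}
\begin{minipage}{9cm}
\small
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

\subsection{The problem}
We are interested in the entire minimizers of the Allen--Cahn energy
\begin{equation}\label{energy}
\E(u;\Omega)=\int_\Omega\Big(\frac12\,a(x)\nabla u\cdot\nabla u+W(x,u)\Big)\,dx,\qquad \Omega\subset\R^n,\quad n\ge2,
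\end{equation}
in a {\it periodic medium}. By this we mean that the symmetric matrix $a(x)$ and the potential $W(x,t)$, $t\in[-1,1]$, are measurable and $\Z^n$-periodic in $x$. The potential is of class $C^2$ in $t$, and primes denote derivatives in this variable. We fix $\Lambda\ge3$, set $\theta=1-1/\Lambda$ and assume that, for all $x$, $\xi$ and $t$,
\begin{equation}\label{H1}
\frac{|\xi|^2}{\Lambda}\le a(x)\xi\cdot\xi\le\Lambda|\xi|^2,\qquad \frac{(1-t^2)^2}{\Lambda}\le W(x,t)\le\Lambda(1-t^2)^2,
\end{equation}
\begin{equation}\label{H2}
|W''(x,t)|\le\Lambda,\qquad\qquad W''(x,t)\ge\frac1\Lambda\quad\mbox{ if }|t|\ge\theta.
\end{equation}
The model is $W=b(x)(1-t^2)^2$, with $b$ between two positive constants. A {\it minimizer} is a function $u\in H^1_{\rm loc}(\R^n;[-1,1])$ such that $\E(u;B)\le\E(g;B)$ for every ball $B$ and every $g\in u+H^1_0(B)$ with $|g|\le1$.

\begin{oss}[Symmetries]\label{oss:sym}
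If $u$ is a minimizer, so is $u(\cdot+z)$ for $z\in\Z^n$. Other translations, as well as rotations, change the functional. The function $-u$ is a minimizer for the potential $W(x,-t)$, which again satisfies \eqref{H1} and \eqref{H2}. Thus every statement on the phase $+1$ has a twin for the phase $-1$.
\end{oss}

From far away, a minimizer looks like a partition of the space into two phases. Suppose that, along some sequence of scales, this partition consists of two half-spaces.
\begin{quote}
{\it Must the interface stay at a bounded distance from a hyperplane?}
\end{quote}
The assumption locates the interface in $B_R$ only up to an error $o(R)$, and only for some radii $R$. We show that the answer is yes, for every dimension, every direction and every medium as above.

\subsection{Background and recent developments}
In a homogeneous medium, the positive answer is the flatness theorem of Savin \cite{Sa}: an asymptotically flat minimizer depends on one variable only. This is the core of his results on De Giorgi's conjecture. Another proof is due to Wang \cite{Wa}, and there are extensions to the $p$-Laplacian \cite{VSS} and to nonlocal energies \cite{DSV}. These proofs go through an {\it improvement of flatness}, which is inherited from a linear elliptic equation solved in the limit by flat interfaces. For $n\ge8$ there are minimizers which are not flat, see \cite{LWW} and also \cite{dPKW}.

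The study of minimizers in periodic media goes back to Moser \cite{Mos} and Bangert \cite{Ba}; see the monograph \cite{RS}. Caffarelli and de la Llave \cite{CL} constructed, in every direction, minimal hypersurfaces contained in a slab of universal width. Valdinoci \cite{Va} constructed such {\it plane-like} minimizers for energies of the form \eqref{energy}.

Less is known in the converse direction, that is, on which minimizers have this structure. Working with integrands which are periodic in both $x$ and $u$, Bangert \cite{Ba} asked whether a minimizer at bounded distance from an affine function is ordered with respect to its translates, and proved this for rationally independent slopes. The link between his question and De Giorgi's conjecture is discussed in \cite{JV}. Here the bounded distance is an assumption. Moser and Struwe \cite{MS} derived it from a growth condition, but only for integrands that do not depend on $u$. In that case, as in the linear theory of Avellaneda and Lin \cite{AL}, the effective equation is uniformly elliptic.

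For \eqref{energy} the situation is different. The effective problem is an anisotropic perimeter, whose surface tension may have a corner at every rational direction, see \cite{FM} and, for sharp interfaces, \cite{CGN}. There is then no linearized equation from which an improvement of flatness could be inherited. (A milder loss of ellipticity is met in the homogenization of the $p$-Laplacian, see \cite{KS}.) As far as we know, the question above was open even for smooth coefficients and $n=3$.

\subsection{Main result}
A constant is called {\it universal} if it depends on $n$ and $\Lambda$ only.

\begin{teo}\label{teo:main}
Let $u$ be a minimizer and let $\nu$ be a unit vector. Suppose that, for some sequence $R_k\to\infty$,
\begin{equation}\label{blowdown}
u(R_k\,x)\to\sign(x\cdot\nu)\qquad\mbox{ in }L^1_{\rm loc}(\R^n).
\end{equation}
Then
\begin{equation}\label{mono}
u(x+z)>u(x)\qquad\mbox{ for every $x\in\R^n$ and every $z\in\Z^n$ with $z\cdot\nu>0$.}
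\end{equation}
Moreover, there exist $t_*\in\R$ and a universal constant $C$ such that
\begin{equation}\label{planelike}
\big|u(x)-\sign(x\cdot\nu-t_*)\big|\le C\,e^{-|x\cdot\nu-t_*|/C}\qquad\mbox{ for every }x\in\R^n.
\end{equation}
\end{teo}

This follows from a quantitative statement. We say that $u$ is {\it $\varepsilon$-flat in $B_R$ in the direction $\nu$} if
\[
u>0\ \mbox{ in }B_R\cap\{x\cdot\nu>\varepsilon R\}\qquad\mbox{ and }\qquad u<0\ \mbox{ in }B_R\cap\{x\cdot\nu<-\varepsilon R\}.
\]

\begin{teo}\label{teo:cone}
There exist universal constants $\varepsilon_0\in(0,1)$ and $C_0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$ and let $u$ be a minimizer which is $\varepsilon$-flat in $B_{R_k}$ in the direction $\nu$, for some sequence $R_k\to\infty$. Then
\[
u(x+z)>u(x)\qquad\mbox{ for every $x\in\R^n$ and every $z\in\Z^n$ with }\ z\cdot\nu>\frac{C_0}{|\log\varepsilon|}\,|z|.
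\]
\end{teo}

For weakly heterogeneous media in low dimension, this applies to all nonconstant minimizers. We set $W_0(t)=(1-t^2)^2/4$.

\begin{coro}\label{coro:low}
Let $n\le7$ and $0<\delta<1$. There exists $\sigma_0=\sigma_0(n,\Lambda,\delta)>0$ such that the following holds if $|a-\mathrm{Id}|\le\sigma_0$ and $|W-W_0|\le\sigma_0W_0$. For every nonconstant minimizer $u$ there is a unit vector $\nu$ such that $u(\cdot+z)>u$ for all $z\in\Z^n$ with $z\cdot\nu>\delta|z|$.
\end{coro}

\begin{oss}[On the conclusion]
By \eqref{planelike}, the blow-down of $u$ is unique. If no nonzero lattice vector is orthogonal to $\nu$, then \eqref{mono} says that the lattice translates of $u$ are totally ordered. This is the property in Bangert's question, obtained without assuming bounded distance from a hyperplane. We make no claim on translations with $z\cdot\nu=0$.

If $a$ and $W$ do not depend on $x$, we may apply Theorem \ref{teo:main} to $u(\cdot/j)$ for every integer $j\ge1$, with a larger $\Lambda$. Then \eqref{mono} holds for all $z\in\mathbb{Q}^n$ with $z\cdot\nu>0$, and by continuity $u$ is a function of $x\cdot\nu$. This gives a new proof of the rigidity of flat minimizers of \cite{Sa}.
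\end{oss}

\begin{oss}[On the assumption]
Condition \eqref{blowdown} is necessary for \eqref{planelike}, and by \cite{LWW} it cannot be dropped for $n\ge8$. Whether all nonconstant minimizers satisfy it in low dimension is a Bernstein problem for the effective surface tension, which we do not solve here.
\end{oss}

\subsection{Main ideas of the paper}
We borrow the scheme used by Brasco, Lindgren and Str\"omqvist \cite{BLSt} for the fractional $p$-diffusion, after \cite{BLSc}. There, the equation is differentiated in a discrete sense and tested with nonlinear functions of the difference between the solution and its translate. The resulting self-improving inequality is applied a finite number of times, and the integral gain is converted into a pointwise one. The procedure is then restarted with the new information. This scheme never linearizes the equation. It only needs differences, so lattice translations are enough, as in \cite{MS}.

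Three further ingredients are needed for interfaces. First, a Legendre transform in the spirit of Toland \cite{To} turns $u$ into a minimizer $v$ of a {\it nonlocal} energy with a kernel $K(x,y)\gtrsim e^{-C|x-y|}$. For such energies, the crossing of two minimizers with difference $w$ has the explicit cost $\iint K(x,y)\,w_+(x)\,w_-(y)$, a fact exploited in \cite{SV,CSV}.

Second, we differentiate along a whole cone of lattice vectors at once, by comparing $v$ with
\[
f_k=\max\big\{v(\cdot-z)\,:\,z\cdot\nu-\delta|z|\ge \tau+k\big\},\qquad k=0,1,\dots
\]
Suprema of translates are a classical tool for flat free boundaries \cite{Caf}. Here they form an ordered family of subminimizers, which we use as a discrete version of a nonlocal calibration \cite{Cab}. This gives Lemma \ref{lm:diff}, our substitute for the differentiated equation.

Third, we measure the set $S$ where the two phases are in the wrong order with respect to the cone. If they are in the right order in $B_R$ up to an error $R/\lambda$, and we increase $\delta$ by $\omega$, we obtain an estimate of the form
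\begin{equation}\label{scheme}
\#S_{\rm new}\lesssim\frac{e^{C/\omega}}{\lambda}\,\#S_{\rm old}.
\end{equation}
We take $\omega\simeq1/\log\lambda$ and apply \eqref{scheme} exactly $4n+2$ times. The density estimates then improve the error from $R/\lambda$ to $R/\lambda^2$. It is essential that $\lambda$ gets squared: the losses $1/\log\lambda$ are summable along such a sequence, while they would not be along dyadic scales. In this way we descend to scales of order one. A last use of Lemma \ref{lm:diff}, with a single translate, removes the remaining error.

\subsection{Plan of the paper}
Section \ref{sec:prel} contains the notation and the density estimates. The nonlocal formulation and its discrete differentiation are in Section \ref{sec:dual}. In Section \ref{sec:improve} we prove \eqref{scheme} and the improvement of the error, which is iterated in Section \ref{sec:iter}. Section \ref{sec:mono} deals with exact monotonicity. The results stated above are proved in Section \ref{sec:main}.

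\section{Preliminaries}\label{sec:prel}

\subsection{Notation}
The letters $c$ and $C$ stand for positive universal constants, which may change from line to line. We write $B_r(x)$ for open balls, $\#S$ for the cardinality of $S$, $t_\pm=\max\{\pm t,0\}$ and $\langle f,g\rangle=\int_{\R^n}fg\,dx$. For $z\in\Z^n$ we set $Q_z=z+[0,1)^n$.

By \eqref{H1}, both $W$ and $W'$ vanish at $t=\pm1$. We extend the potential by $W(x,t)=W''(x,\pm1)(t\mp1)^2/2$ for $\pm t>1$. The extension is nonnegative, of class $C^2$, and $|W''|\le\Lambda$. Truncating at $\pm1$ does not increase the energy, so a minimizer is minimal also without the constraint $|g|\le1$. In particular it solves
\begin{equation}\label{PDE}
\dv(a\nabla u)=W'(x,u)\qquad\mbox{ in }\R^n.
\end{equation}
We use two facts from the De Giorgi--Nash--Moser theory, see \cite[Chapter 4]{HL}. The first is that, for a universal $\alpha>0$,
\begin{equation}\label{holder}
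[u]_{C^{0,\alpha}(B_1(x))}+\int_{B_1(x)}|\nabla u|^2\le C\qquad\mbox{ for every }x\in\R^n.
\end{equation}
The second is that every solution of $\dv(a\nabla g)=b\,g$ in $\R^n$, with $|b|\le\Lambda$, satisfies
\begin{equation}\label{locmax}
g_+(x)\le C\int_{B_1(x)}g_+\qquad\mbox{ for every }x\in\R^n.
\end{equation}

\subsection{Density estimates}
From now on $u$ is a minimizer. We encode its two phases by the disjoint sets
\[
\PP=\{z\in\Z^n\,:\,u>\theta\mbox{ on }Q_z\},\qquad \MM=\{z\in\Z^n\,:\,u<-\theta\mbox{ on }Q_z\}.
\]
The next result is due to Caffarelli and C\'ordoba \cite{CC} in the homogeneous case; see also \cite{Va}. We include a proof, since our coefficients are only measurable.

\begin{lm}\label{lm:density}
There exist universal constants $c_0>0$ and $r_0\ge\sqrt n$ such that, for every $r\ge r_0$:
\begin{enumerate}
\item[(i)] $\E(u;B_r(x_0))\le C\,r^{n-1}$ for every $x_0\in\R^n$;
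\item[(ii)] if $u(x_0)\ge-\theta$, then $|\{u>0\}\cap B_r(x_0)|\ge c_0\,r^n$;
\item[(iii)] if $z\in\Z^n\setminus\MM$, then $\#(\PP\cap B_r(z))\ge c_0\,r^n$.
\end{enumerate}
The same holds with the two phases exchanged.
\end{lm}

\begin{proof}
Balls are centered at $x_0$. We set $g=1+u$ and $\mu(r)=\int_{B_r}(|\nabla g|^2+g^2)$. For $r\ge1$, let $\chi_r$ be the $1$-Lipschitz function which equals $1$ on $B_r$ and $0$ outside $B_{r+1}$. We compare $u$ with $-1+(1-\chi_r)\,g$. Since $W(x,t)\le4\Lambda(1+t)^2$ on $[-1,1]$, we get
\begin{equation}\label{dens1}
\E(u;B_r)\le C\,\big(\mu(r+1)-\mu(r)\big).
\end{equation}
Together with \eqref{holder}, this gives (i).

Let $A_r=\{u>0\}\cap B_r$ and $\Delta=\mu(r+2)-\mu(r)$. We have $g^2\le\Lambda W(x,u)$ where $u\le0$, hence
\begin{equation}\label{dens2}
\mu(r)\le C\,\E(u;B_r)+4\,|A_r|.
\end{equation}
The function $\psi=\min\{(1+2u)_+,1\}$ satisfies $\psi\le Cg^2$ and $|\nabla\psi|\le C(|\nabla u|^2+W(x,u))$. The $W^{1,1}$ Sobolev inequality for $\chi_r\psi$ and \eqref{dens1} yield
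\[
|A_r|^\frac{n-1}{n}\le C\,\E(u;B_{r+1})+C\int_{B_{r+1}\setminus B_r}g^2\le C\,\Delta.
\]
Thus $\mu(r)\le C(\Delta+\Delta^{n/(n-1)})$. If $u(x_0)\ge-\theta$, then $\mu(1)\ge c$ by \eqref{holder}. It follows that $\Delta\ge c\,\mu(r)^{(n-1)/n}$, and then $\mu(r+2)^{1/n}\ge\mu(r)^{1/n}+c$. Hence $\mu(r)\ge c\,r^n$, and (ii) follows from \eqref{dens2} and (i) for $r$ large.

Finally, let $z\notin\MM$. We apply (ii) at a point of $Q_z$ where $u\ge-\theta$. For $r$ large, at least $c\,r^n$ cubes $Q_y$ with $y\in B_r(z)$ meet $\{u>0\}$, and none of these $y$ is in $\MM$. If $y\notin\PP\cup\MM$, then $|u|\le\theta$ somewhere in $Q_y$, so that $\E(u;B_{1+\sqrt n}(y))\ge c$ by \eqref{holder}. By (i), there are at most $C\,r^{n-1}$ such points in $B_r(z)$. This proves (iii).
\end{proof}

In particular, every lattice point outside $\MM$ is at distance less than $r_0$ from $\PP$, and every lattice point outside $\PP$ is at distance less than $r_0$ from $\MM$.

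\section{Nonlocal formulation}\label{sec:dual}

\subsection{The transform of a minimizer}
Let $\kappa=2\Lambda$ and let $H_t(x,y)$ be the heat kernel of $\dv(a\nabla\,\cdot\,)$. We set
\[
K(x,y)=\kappa\int_0^\infty e^{-\kappa t}H_t(x,y)\,dt,\qquad \K f(x)=\int_{\R^n}K(x,y)f(y)\,dy.
\]
The kernel is symmetric, $K(x+z,y+z)=K(x,y)$ for $z\in\Z^n$, and $\K1=1$. For bounded $f$, the function $\K f$ is the unique bounded solution of $\kappa g-\dv(a\nabla g)=\kappa f$. It is continuous, and it belongs to $H^1(\R^n)$ if in addition $f\in L^2(\R^n)$. Aronson's estimates \cite{Ar} state that
\[
c\,t^{-n/2}e^{-C|x-y|^2/t}\le H_t(x,y)\le C\,t^{-n/2}e^{-c|x-y|^2/t}.
\]
We integrate the first one over $1+|x-y|\le t\le2+|x-y|$. The second one gives $\int H_t(x,y)e^{\gamma|x-y|}dy\le Ce^{C\gamma^2t}$. Therefore, for a universal $\gamma_0>0$,
\begin{equation}\label{kernel}
K(x,y)\ge c\,e^{-C|x-y|}\qquad\mbox{ and }\qquad\int_{\R^n}K(x,y)\,e^{\gamma_0|x-y|}\,dy\le C.
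\end{equation}

We now introduce
\[
\Phi(x,t)=\frac{t^2}{2}-\frac{W(x,t)}{\kappa},\qquad G(x,\rho)=\sup_{t\in\R}\big(\rho\,t-\Phi(x,t)\big),\qquad \beta=1-\frac1{\kappa\Lambda}.
\]
By \eqref{H2} we have
\begin{equation}\label{Phi}
\frac12\le\Phi''\le\frac32,\qquad\qquad\Phi''(x,t)\le\beta<1\quad\mbox{ if }\theta\le|t|\le1,
\end{equation}
and $\Phi'(x,\pm1)=\pm1$. The {\it transform} of the minimizer $u$ is
\[
v(x)=\Phi'(x,u(x))\in[-1,1].
\]
The transform of $u(\cdot+z)$ is $v(\cdot+z)$, and equation \eqref{PDE} reads $u=\K v$. Since $1\mp v\le\frac32(1\mp u)$ and $\Lambda\ge3$, we have
\begin{equation}\label{half}
v>\frac12\ \mbox{ on $Q_z$ if }z\in\PP,\qquad v<-\frac12\ \mbox{ on $Q_z$ if }z\in\MM.
\end{equation}

\begin{lm}\label{lm:decay}
If $\Z^n\cap B_r(x)\subset\PP$, then $1-u(x)\le Ce^{-cr}$ and $1-v(x)\le Ce^{-cr}$. The same holds for $\MM$, with $1+u$ and $1+v$.
\end{lm}

\begin{proof}
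Let $g=1-u$ and $F=\{u\le\theta\}$. By \eqref{Phi} we have $1-v\le\beta g+2\cdot1_F$, so that $g\le\K(\beta g+2\cdot1_F)$. By Jensen's inequality and \eqref{kernel}, there is a universal $\gamma\in(0,\gamma_0)$ with
\[
\beta\int_{\R^n}K(y,y')\,e^{\gamma|y-y'|}\,dy'\le\frac{1+\beta}2\qquad\mbox{ for every }y.
\]
The function $d=\min\{r,\operatorname{dist}(\cdot,F)\}$ is bounded, $1$-Lipschitz and vanishes on $F$. Hence $A=\sup(g\,e^{\gamma d})$ is finite and satisfies $A\le\frac{1+\beta}{2}A+C$. Thus $A\le C$, and we conclude because $d(x)\ge r-\sqrt n$.
\end{proof}

\subsection{Subminimizers}
For bounded measurable $f$ and $\phi$, with $\phi$ compactly supported, we define
\[
\D(f;\phi)=\int_{\R^n}\big(G(x,f+\phi)-G(x,f)\big)\,dx-\langle\phi,\K f\rangle-\frac12\,\langle\phi,\K\phi\rangle.
\]
This is the increment of the formal energy $\int G(x,f)-\frac12\langle f,\K f\rangle$. By the symmetry of $K$,
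\begin{equation}\label{cocycle}
\D(f;\phi_1+\phi_2)=\D(f;\phi_1)+\D(f+\phi_1;\phi_2).
\end{equation}

\begin{lm}\label{lm:dual}
If $v$ is the transform of a minimizer, then $\D(v;\phi)\ge0$ for every $\phi$ as above.
\end{lm}

\begin{proof}
By minimality and \eqref{PDE},
\[
\int_{\R^n}\Big(\frac12\,a\nabla\psi\cdot\nabla\psi+W(x,u+\psi)-W(x,u)-W'(x,u)\,\psi\Big)\,dx\ge0
\]
for every compactly supported $\psi\in H^1(\R^n)$. Since $|W''|\le\Lambda$, this extends by density to all $\psi\in H^1(\R^n)$. In terms of $\Phi$, it reads
\[
\frac12\int_{\R^n}\Big(\frac1\kappa\,a\nabla\psi\cdot\nabla\psi+\psi^2\Big)\,dx\ge\int_{\R^n}\big(\Phi(x,u+\psi)-\Phi(x,u)-v\,\psi\big)\,dx.
\]
We choose $\psi=\K\phi$, so that the left-hand side equals $\frac12\langle\phi,\K\phi\rangle$. We have $\Phi(x,u)=uv-G(x,v)$ and $\Phi(x,u+\psi)\ge(u+\psi)(v+\phi)-G(x,v+\phi)$. Hence the right-hand side is at least
\[
\langle\phi,u\rangle+\langle\phi,\K\phi\rangle-\int_{\R^n}\big(G(x,v+\phi)-G(x,v)\big)\,dx.
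\]
Since $u=\K v$, the lemma follows.
\end{proof}

\begin{defi}
A measurable $f:\R^n\to[-1,1]$ is a {\it subminimizer} if $\D(f;-\phi)\ge0$ for every bounded and compactly supported $\phi\ge0$.
\end{defi}

By Lemma \ref{lm:dual}, the lattice translates of $v$ and the constant $-1$ are subminimizers.

\begin{lm}\label{lm:max}
The maximum of two subminimizers is a subminimizer.
\end{lm}

\begin{proof}
Suppose that $\phi\ge0$, that $h\ge f$ everywhere and that $h=f$ on $\{\phi>0\}$. Then
\begin{equation}\label{touch}
\D(h;-\phi)-\D(f;-\phi)=\langle\phi,\K(h-f)\rangle\ge0.
\end{equation}
Now let $f,g$ be subminimizers, $h=\max\{f,g\}$ and $\phi\ge0$. We set $\phi_1=\min\{\phi,h-g\}$ and $\phi_2=\phi-\phi_1$. Then $h=f$ on $\{\phi_1>0\}$. Also $h-\phi_1\ge g$, with equality on $\{\phi_2>0\}$. By \eqref{cocycle} and \eqref{touch},
\[
\D(h;-\phi)=\D(h;-\phi_1)+\D(h-\phi_1;-\phi_2)\ge\D(f;-\phi_1)+\D(g;-\phi_2)\ge0.\qedhere
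\]
\end{proof}

\subsection{Discrete differentiation}
We now compare $v$ with a whole ordered family of subminimizers.

\begin{lm}\label{lm:diff}
Let $v$ be the transform of a minimizer and let $f_0\ge f_1\ge\dots\ge f_{\bar k}\equiv-1$ be subminimizers. Set
\[
w_k=f_k-v\qquad\mbox{ and }\qquad\phi_k=(w_k)_+-(w_{k+1})_+\ge0.
\]
Then, for every continuous $\eta\ge0$ which tends to $0$ at infinity,
\begin{equation}\label{caccioppoli}
\begin{split}
\sum_{k<\bar k}\iint K(x,y)\,&\eta(x)\,\phi_k(x)\,(w_k)_-(y)\,dx\,dy\\
&\le\iint K(x,y)\,\big(\eta(x)-\eta(y)\big)_+\,(w_0)_+(x)\,(w_0)_+(y)\,dx\,dy.
\end{split}
\end{equation}
\end{lm}

\begin{proof}
Let $D$ be a bounded measurable set and $\psi_k=1_D\,\phi_k$. Since $(w_{\bar k})_+=0$, we have $\sum_{l\ge k}\psi_l=1_D(w_k)_+$. With $\Psi=1_D(w_0)_+$, we know that
\begin{equation}\label{sum}
\D(v;\Psi)+\sum_k\D(f_k;-\psi_k)\ge0.
\end{equation}
We claim that the terms containing $G$ cancel pointwise. This is clear where $\Psi=0$. At any other point, let $j$ be the largest index with $f_j>v$. There
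\[
v+\Psi=f_0,\qquad f_k-\psi_k=f_{k+1}\ \mbox{ for }k<j,\qquad f_j-\psi_j=v,\qquad\psi_k=0\ \mbox{ for }k>j.
\]
So the values $v,f_0,\dots,f_j$ are only permuted, which proves the claim. What is left of \eqref{sum} is
\[
\begin{split}
0&\le\sum_k\langle\psi_k,\K w_k\rangle-\frac12\sum_{k,l}\langle\psi_k,\K\psi_l\rangle-\frac12\sum_k\langle\psi_k,\K\psi_k\rangle\\
&=\sum_k\Big\langle\psi_k,\K\Big(w_k-\sum_{l\ge k}\psi_l\Big)\Big\rangle=\sum_k\Big\langle\psi_k,\K\big(1_{\R^n\setminus D}\,(w_k)_+-(w_k)_-\big)\Big\rangle.
\end{split}
\]
Since $(w_k)_+\le(w_0)_+$, we obtain
\[
\sum_k\big\langle1_D\,\phi_k,\K(w_k)_-\big\rangle\le\big\langle1_D\,(w_0)_+,\K\big(1_{\R^n\setminus D}\,(w_0)_+\big)\big\rangle.
\]
We take $D=\{\eta>s\}$ and integrate over $s>0$ to get \eqref{caccioppoli}.
\end{proof}

\section{Improvement of the ordering}\label{sec:improve}

We fix a unit vector $\nu$ and, for $0\le\delta\le1$, we set
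\[
\ell_\delta(z)=z\cdot\nu-\delta\,|z|,\qquad z\in\R^n.
\]
This function is positively $1$-homogeneous, $\ell_\delta(z)\le|z|$, and
\[
\ell_\delta(z+z')\ge\ell_\delta(z)+\ell_\delta(z'),\qquad|\ell_\delta(z)-\ell_\delta(z')|\le2\,|z-z'|.
\]

\begin{defi}
We say that $u$ is {\it $(\delta,m)$-ordered} in a ball $B$ if
\[
\ell_\delta(x-y)\le m\qquad\mbox{ for every $x\in\MM\cap B$ and }y\in\PP\cap B.
\]
\end{defi}

Roughly speaking, the phases are then separated by a Lipschitz graph with slope of order $\delta$, up to an error $m$. The property is preserved if we increase $\delta$ or $m$, or if we shrink $B$.

\begin{prop}\label{prop:improve}
There exist universal constants $\lambda_0\ge16$ and $C_1$ with the following property. Let $0\le\delta\le1/2$ and $\lambda_0\le\lambda\le R^{1/4}$. If $u$ is $(\delta,R/\lambda)$-ordered in $B_R(x_0)$, then it is
\[
\Big(\delta+\frac{C_1}{\log\lambda},\ \frac{R}{\lambda^2}\Big)\mbox{-ordered in }B_{R/4}(x_0).
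\]
\end{prop}

\begin{proof}
Balls with no indicated center are centered at $x_0$. The proof has six steps.

\step{Step 1: Choice of the parameters.}
We use two universal constants $A\ge1$ and $C_*\ge1$, to be fixed in Steps 4 and 5. They will not depend on $\omega$ or $\lambda_0$. We set
\[
N=4n+2,\qquad\omega=\frac{2\,C_*}{\log\lambda},\qquad d=\frac{R}{\lambda\,\omega},\qquad L=\frac{50\,r_0}{\omega},\qquad\sigma=\frac{R}{24\,N},
\]
and, for $i=0,\dots,N$,
\[
\delta_i=\delta+(i+1)\,\omega,\qquad t_i=A^i\,R^{1/3},\qquad R_i=\frac R2-3\,i\,\sigma.
\]
Note that $R_N=3R/8$. Since $R\ge\lambda^4$, by taking $\lambda_0$ large we can ensure that
\begin{equation}\label{small}
\delta_N\le\frac34,\quad 2d+\sqrt n\le\sigma,\quad L+r_0\le\sigma,\quad 18\,r_0\le t_0,\quad2\,t_N\le R^{1/2}\le\sigma,
\end{equation}
and that the bound $Ce^{-c\,t_0}$ of Lemma \ref{lm:decay} is at most $R^{-n}$. We have $\ell_\delta(z)\ge\ell_{\delta_i}(z)+\omega|z|$, so the assumption gives
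\begin{equation}\label{short}
x\in\MM\cap B_R,\quad y\in\PP\cap B_R,\quad\ell_{\delta_i}(x-y)\ge0\qquad\Longrightarrow\qquad|x-y|\le d.
\end{equation}
The sets to be estimated are
\[
S_i=\big\{x\in\MM\cap B_{R_i}\,:\,\ell_{\delta_i}(x-y)\ge t_i\mbox{ for some }y\in\PP\cap B_R\big\}.
\]
In Steps 2--5 we fix $i<N$ and write $\ell=\ell_{\delta_i}$, $t=t_i$ and $\tau=9\,t$.

\step{Step 2: The envelopes and the right-hand side.}
For integers $k\ge0$ let
\[
\Gamma_k=\Big\{z\in\Z^n\,:\,|z|\le\frac R4,\ \ell(z)\ge\tau+k\Big\},\qquad f_k=\max_{z\in\Gamma_k}v(\cdot-z),
\]
with $f_k\equiv-1$ if $\Gamma_k$ is empty. The sets $\Gamma_k$ are finite, nested and eventually empty. By Lemma \ref{lm:max}, we may apply Lemma \ref{lm:diff} to the $f_k$. We take $0\le\eta\le1$ with Lipschitz constant $1/\sigma$, equal to $1$ on $B_{R_{i+1}+\sigma}$ and to $0$ outside $B':=B_{R_{i+1}+2\sigma}$. Let $\mathcal I$ be the left-hand side of \eqref{caccioppoli}. Using $w_0\le2$ and \eqref{kernel}, we get
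\[
\mathcal I\le\frac CR\int_{B'}(w_0)_+\,dx.
\]
Let $x$ belong to $Z=B'\cap\{w_0>R^{-n}\}$. For some $z\in\Gamma_0$ we have $v(x-z)-v(x)>R^{-n}$. In particular, both $1-v(x)$ and $1+v(x-z)$ exceed $R^{-n}$. By Lemma \ref{lm:decay}, the ball $B_t(x)$ contains a lattice point outside $\PP$, and $B_t(x-z)$ contains a lattice point outside $\MM$. By Lemma \ref{lm:density}, there are a point $y\in\PP\cap B_{2t}(x-z)$ and at least $c_0t^n$ points $x'\in\MM\cap B_{2t}(x)$. They satisfy $x'\in B_{R_i}$, $y\in B_R$ and
\[
\ell(x'-y)\ge\ell(z)-8\,t\ge t.
\]
Thus $\#(S_i\cap B_{2t}(x))\ge c_0t^n$ for every $x\in Z$. Integrating over $Z$, we find $|Z|\le C\,\#S_i$. Therefore
\begin{equation}\label{upper}
\mathcal I\le\frac CR\,(\#S_i+1).
\end{equation}

\step{Step 3: The left-hand side.}
Let $X$ be the set of the points $p\in\MM$ with $Q_p\subset B_{R_{i+1}+\sigma}$ such that:
\begin{enumerate}
\item[(a)] $p-z\in\PP$ for some $z\in\Gamma_0$;
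\item[(b)] there is $q\in\PP$ with $|p-q|\le L$ and $\ell(p-q)\ge3\,r_0$.
\end{enumerate}
Take $p\in X$ and $q$ as in (b). Let $k_*$ be the largest $k$ such that $p-\Gamma_k$ meets $\PP$, which exists by (a). We claim that
\begin{equation}\label{claim}
q-\Gamma_{k_*}\subset\MM.
\end{equation}
Otherwise there are $z\in\Gamma_{k_*}$ and $y\in\PP$ with $|q-z-y|<r_0$. Then
\[
\ell(p-y)\ge\ell(p-q)+\ell(z)-2\,r_0\ge\tau+k_*+1.
\]
By \eqref{small} we have $y\in B_R$, so that $|p-y|\le d\le R/4$ by \eqref{short}. Hence $p-y\in\Gamma_{k_*+1}$, against the definition of $k_*$.

By \eqref{half} and \eqref{claim}, on $Q_q$ we have $v>1/2$ and $f_k<-1/2$ for all $k\ge k_*$. On $Q_p$ we have $v<-1/2$ and $f_{k_*}>1/2$. So, for $x\in Q_p$ and $x'\in Q_q$,
\[
\sum_k\phi_k(x)\,(w_k)_-(x')\ge\sum_{k\ge k_*}\phi_k(x)=(w_{k_*})_+(x)\ge1.
\]
The lower bound in \eqref{kernel} now gives $\mathcal I\ge c\,e^{-CL}\,\#X$. Together with \eqref{upper}, this shows that
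\begin{equation}\label{X}
\#X\le\frac{C\,e^{C/\omega}}{R}\,(\#S_i+1).
\end{equation}

\step{Step 4: Each point of $S_{i+1}$ produces many points of $X$.}
Let $x\in S_{i+1}$ and let $y\in\PP\cap B_R$ satisfy $\ell_{\delta_{i+1}}(x-y)\ge t_{i+1}$. We set
\[
r=|x-y|,\qquad h=\ell(x-y),\qquad s=\frac h8.
\]
By \eqref{short} we have $A\,t+\omega\,r\le h\le r\le d$. We are going to prove that
\begin{equation}\label{many}
\#\big(X\cap B_{2r}(x)\big)\ge c\,(\omega\,r)^{n-1}.
\end{equation}
By Lemma \ref{lm:density}, each of the sets $P'=\PP\cap B_s(y)$ and $M'=\MM\cap B_s(x)$ has at least $c_0s^n$ points.

Call $y'\in P'$ {\it deep} if $\ell(y'-y'')\ge\tau$ for some $y''\in P'$. We cover $B_s(y)$ with at most $Cs^{n-1}$ cylinders of radius $1$ and axis parallel to $\nu$. In one of them, let $y''$ be a point of $P'$ with the least value of $y''\cdot\nu$. Since $\delta_i\le3/4$, any other point $y'\in P'$ of that cylinder satisfies
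\[
\ell(y'-y'')\ge\frac14\,(y'-y'')\cdot\nu-2.
\]
So each cylinder contains at most $C\,t$ points of $P'$ which are not deep. Their total number is at most $C\,t\,s^{n-1}\le8\,C\,s^n/A$. We fix $A$ so large that at least $c_0s^n/2$ points are deep.

There are at least $c_0^2s^{2n}/2$ pairs $(x',y')$ with $x'\in M'$ and $y'$ deep. The difference $x'-y'$ lies in $B_{2s}(x-y)$ and takes at most $Cs^n$ values. Hence there exist $\zeta\in\Z^n\cap B_{2s}(x-y)$ and a set $Y$ of deep points such that
\[
\#Y\ge c\,s^n,\qquad Y+\zeta\subset M',\qquad\ell(\zeta)\ge\frac h2,\qquad|\zeta|\le\frac54\,r.
\]
We split $\zeta$ into $J=\lfloor h/(18\,r_0)\rfloor$ equal parts. By \eqref{small} we have $J\ge h/(36\,r_0)$, so
\[
\ell\Big(\frac\zeta J\Big)\ge9\,r_0\qquad\mbox{ and }\qquad\frac{|\zeta|}{J}\le\frac{45\,r_0}{\omega}.
\]
For $0\le j\le J$ we pick $\zeta_j\in\Z^n$ within distance $\sqrt n$ of $j\zeta/J$, with $\zeta_0=0$ and $\zeta_J=\zeta$. Given $y'\in Y$, let $j\ge1$ be the first index such that
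\[
p:=y'+\zeta_j\in\MM.
\]
We check that $p\in X\cap B_{2r}(x)$.
\begin{itemize}
\item The point $p$ is within distance $\sqrt n$ of the segment from $y'$ to $y'+\zeta$. Thus $|p-x|\le r+s+\sqrt n<2r$. By \eqref{small}, $Q_p\subset B_{R_{i+1}+\sigma}$.
\item Since $y'$ is deep, $\ell(y'-y'')\ge\tau$ for some $y''\in P'$. Also $\ell(\zeta_j)\ge9\,r_0-2\sqrt n\ge0$. Hence $\ell(p-y'')\ge\tau$, while $|p-y''|\le2r\le R/4$. This is (a).
\item Since $y'+\zeta_{j-1}\notin\MM$, there is $q\in\PP$ within distance $r_0$ of this point. Then $|p-q-\zeta/J|\le3\,r_0$, which gives (b).
\end{itemize}
The point $y'$ is determined by $p$ and $j$, so each $p$ is obtained at most $J\le s$ times. We have found at least $c\,s^{n-1}$ points, and \eqref{many} follows from $s\ge\omega r/8$.

\step{Step 5: The recursive inequality.}
To each $x\in S_{i+1}$ we have attached a ball $B_{2r}(x)$, with $1\le r\le d$, for which \eqref{many} holds. By Vitali's lemma we can select disjoint ones $B_{2r_\alpha}(x_\alpha)$ such that the balls $B_{6r_\alpha}(x_\alpha)$ cover $S_{i+1}$. Then
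\[
\#S_{i+1}\le C\sum_\alpha r_\alpha^n\le C\,d\sum_\alpha r_\alpha^{n-1}\le C\,d\,\omega^{1-n}\,\#X.
\]
We insert \eqref{X} and recall that $d/R=1/(\lambda\,\omega)$ and $\omega\le1$. For a universal $C_*\ge1$, which we now fix, we get
\[
\#S_{i+1}\le\frac{e^{C_*/\omega}}{\lambda}\,(\#S_i+1)=\lambda^{-1/2}\,(\#S_i+1).
\]
We apply this for $i=0,\dots,N-1$. Since $\#S_0\le CR^n$, we arrive at
\begin{equation}\label{final}
\#S_N\le C\,R^n\,\lambda^{-2n-1}+1.
\end{equation}

\step{Step 6: From the measure to a pointwise bound.}
Let $m=R/\lambda^2$ and observe that $m\ge R^{1/2}\ge2\,t_N$. Suppose that $\ell_{\delta_N}(x-y)>m$ for some $x\in\MM\cap B_{R/4}$ and $y\in\PP\cap B_{R/4}$. Every $x'\in\MM\cap B_{m/4}(x)$ then lies in $B_{R_N}$ and satisfies $\ell_{\delta_N}(x'-y)\ge m/2\ge t_N$. By Lemma \ref{lm:density},
\[
\#S_N\ge c\,m^n=c\,R^n\,\lambda^{-2n}.
\]
Since $m\ge\lambda^2$, this contradicts \eqref{final} if $\lambda_0$ is large enough. The proposition follows with $C_1=2\,(N+1)\,C_*$.
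\end{proof}

\section{Ordering at all large scales}\label{sec:iter}

By iterating Proposition \ref{prop:improve}, we can transfer flatness at one scale down to scales of order one, with a small total loss in the slope.

\begin{teo}\label{teo:scales}
There exist universal constants $\lambda_1$ and $C_2$, with $C_2/\log\lambda_1\le1/2$, for which the following holds. Let $\lambda\ge\lambda_1$ and $R\ge\lambda^4$. If $u$ is $(0,R/\lambda)$-ordered in $B_R(x_0)$, then it is
\[
\Big(\frac{C_2}{\log\lambda},\ r^{3/4}\Big)\mbox{-ordered in }B_r(x_0),\qquad\mbox{ for every }\lambda\le r\le R^{1/2}.
\]
\end{teo}

\begin{proof}
We take $C_2=23\,C_1$ and $\lambda_1\ge\lambda_0^4$ such that $C_2/\log\lambda_1\le1/2$. All the slopes below are at most $C_2/\log\lambda$, so they are admissible in Proposition \ref{prop:improve}. Balls are centered at $x_0$.

\step{Step 1: Reaching a power rate.}
Let
\[
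R_j=4^{-j}R,\qquad\mu_j=\lambda^{(3/2)^j},\qquad\delta_j=\sum_{l<j}\frac{C_1}{\log\mu_l}\le\frac{3\,C_1}{\log\lambda},
\]
and let $J\ge1$ be the first index with $\mu_J>R_J^{1/4}$. Since $\mu_j\ge16$, we have $R_j/\mu_j^2\le R_{j+1}/\mu_{j+1}$. By Proposition \ref{prop:improve} and induction, $u$ is $(\delta_j,R_j/\mu_j)$-ordered in $B_{R_j}$ for all $j\le J$. In particular, it is $(\delta_J,R_J^{3/4})$-ordered in $B_{R_J}$. Moreover $4^J\le\mu_{J-1}\le R^{1/4}$, so that $R_J\ge R^{3/4}$.

\step{Step 2: Descent.}
Let $\lambda\le r\le R^{1/2}$. Then $\log R_J/\log r\ge3/2$, and we can write this ratio as $\gamma^I$, with an integer $I\ge1$ and $6/5\le\gamma\le3/2$. We set $\varrho_i=r^{\gamma^i}$, so that $\varrho_0=r$ and $\varrho_I=R_J$.

Suppose that $u$ is $(\delta,\varrho_i^{3/4})$-ordered in $B_{\varrho_i}$ for some $i\ge1$. We apply Proposition \ref{prop:improve} with the ratio $\varrho_i^{1/4}\ge\lambda_0$. Since $\varrho_i^{1/2}\le\varrho_{i-1}^{3/4}$ and $\varrho_{i-1}\le\varrho_i/4$, we find that $u$ is
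\[
\Big(\delta+\frac{4\,C_1}{\gamma^i\log r},\ \varrho_{i-1}^{3/4}\Big)\mbox{-ordered in }B_{\varrho_{i-1}}.
\]
We use this for $i=I,\dots,1$. The slope increases in total by at most $20\,C_1/\log\lambda$, which gives the conclusion.
\end{proof}

\section{Monotonicity along the lattice}\label{sec:mono}

The first lemma is the usual starting point of the sliding method, see for example \cite{BHM}.

\begin{lm}\label{lm:start}
Let $\zeta\in\Z^n$. Suppose that every $y\in\Z^n$ satisfies $y\in\MM$ or $y+\zeta\in\PP$. Then $u\le u(\cdot+\zeta)$.
\end{lm}

\begin{proof}
Let $g=u-u(\cdot+\zeta)$. Where $g(x)>0$, the values $u(x)$ and $u(x+\zeta)$ are both below $-\theta$ or both above $\theta$. By \eqref{Phi} and periodicity, $v-v(\cdot+\zeta)\le\beta\,g_+$ in $\R^n$. Applying $\K$, we get $g\le\beta\sup g_+$. Hence $g_+=0$.
\end{proof}

In a periodic medium we cannot slide $\zeta$ continuously. The next result replaces this step.

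\begin{prop}\label{prop:root}
Let $z\in\Z^n$ and suppose that $u\le u(\cdot+jz)$ for some integer $j\ge1$. Then either $u<u(\cdot+z)$ in $\R^n$, or $u\equiv u(\cdot+z)$.
\end{prop}

\begin{proof}
Let $g=u-u(\cdot+z)$ and $w=v-v(\cdot+z)$. By \eqref{Phi}, these functions have the same sign and $|g|/2\le|w|\le3|g|/2$. The function $g$ solves $\dv(a\nabla g)=b\,g$ with $|b|\le\Lambda$. Hence \eqref{locmax} holds for $w$ as well. The assumption gives
\[
\sum_{i=0}^{j-1}w(x+iz)=v(x)-v(x+jz)\le0,\qquad\mbox{ so that }\qquad w_+(x)\le\sum_{i=0}^{j-1}w_-(x+iz).
\]
Combining these facts with \eqref{kernel}, we find $c'=c'(n,\Lambda,j,z)>0$ such that
\begin{equation}\label{mass}
w_+(x)\le C\int_{B_1(x)}w_+\le C\,j\int_{B_{1+j|z|}(x)}w_-\le\frac1{c'}\,\K w_-(x).
\end{equation}
We apply Lemma \ref{lm:diff} to the transform $v(\cdot+z)$, with $f_0=v$, $f_1\equiv-1$ and $\eta(x)=e^{-\gamma|x|}$, where $0<\gamma\le\gamma_0$. Observe that
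\[
\big(\eta(x)-\eta(y)\big)_+\le\gamma\,|x-y|\,\eta(x)\le\gamma\,|x-y|\,e^{\gamma_0|x-y|/2}\sqrt{\eta(x)\,\eta(y)}.
\]
By \eqref{mass}, \eqref{caccioppoli}, the inequality $2\alpha\alpha'\le\alpha^2+\alpha'^2$ and \eqref{kernel}, we obtain
\[
c'\int_{\R^n}\eta\,w_+^2\le\iint K(x,y)\,\big(\eta(x)-\eta(y)\big)_+\,w_+(x)\,w_+(y)\,dx\,dy\le C\,\gamma\int_{\R^n}\eta\,w_+^2.
\]
The last integral is finite. Taking $\gamma$ small, we conclude that $w\le0$ almost everywhere. Finally $g=\K w$ and $K>0$, so either $g<0$ everywhere or $g\equiv0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We begin with the quantitative statement.

\begin{proof}[Proof of Theorem \ref{teo:cone}]
Let $\lambda=1/(4\varepsilon)$. We choose $\varepsilon_0\le1/16$ so small that $\lambda\ge\lambda_1$. With $C_0=2\,C_2$ we have
\[
\delta:=\frac{C_2}{\log\lambda}\le\frac{C_0}{|\log\varepsilon|}.
\]
By flatness, $u$ is $(0,2\varepsilon R_k)$-ordered in $B_{R_k}$. Given $x_0\in\R^n$, for $k$ large it is thus $(0,R/\lambda)$-ordered in $B_R(x_0)$, with $R=R_k/2$. We apply Theorem \ref{teo:scales} and let $k\to\infty$. We find that $u$ is $(\delta,r^{3/4})$-ordered in every ball of radius $r\ge\lambda$. In particular
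\begin{equation}\label{global}
\ell_\delta(x-y)\le\big(\lambda+|x-y|\big)^{3/4}\qquad\mbox{ for every $x\in\MM$ and }y\in\PP.
\end{equation}
Let $z$ be as in the statement, so that $\ell_\delta(z)>0$. We fix an integer $j\ge1$ with
\[
j\,\ell_\delta(z)-4\,r_0>\big(\lambda+j\,|z|+2\,r_0\big)^{3/4}.
\]
Suppose that $y\notin\MM$ and $y+jz\notin\PP$ for some $y\in\Z^n$. Then there are a point of $\PP$ within distance $r_0$ of $y$ and a point of $\MM$ within distance $r_0$ of $y+jz$. These two points violate \eqref{global}. Hence Lemma \ref{lm:start} applies with $\zeta=jz$, and $u\le u(\cdot+jz)$.

By Proposition \ref{prop:root}, it only remains to exclude that $u\equiv u(\cdot+z)$. Since $u$ takes both signs, Lemma \ref{lm:density} provides points $x\in\MM$ and $y\in\PP$. If $u$ were $z$-periodic, we would have $x+lz\in\MM$ for all $l\in\mathbb{N}$. This contradicts \eqref{global} for $l$ large.
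\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Let $\varepsilon\in(0,\varepsilon_0]$. Suppose that $u(x)\le0$ at some $x\in B_{R_k}$ with $x\cdot\nu>\varepsilon R_k$. By Lemma \ref{lm:density}(ii), the set $\{u<0\}$ then fills a fixed fraction of the ball $B_{\varepsilon R_k}(x)\subset B_{2R_k}\cap\{y\,:\,y\cdot\nu>0\}$. For $k$ large this is impossible by \eqref{blowdown}. The same argument applies to the other phase, so $u$ is $\varepsilon$-flat in $B_{R_k}$ in the direction $\nu$ for $k$ large. Since $\varepsilon$ is arbitrary, Theorem \ref{teo:cone} gives \eqref{mono}.

The sets $\MM$ and $\PP$ are not empty. If $x\in\MM$ and $y\in\PP$, then $u(x)<u(y)$, so $(x-y)\cdot\nu\le0$ by \eqref{mono}. Hence
\[
t_*:=\sup_{x\in\MM}x\cdot\nu\le\inf_{y\in\PP}y\cdot\nu.
\]
By Lemma \ref{lm:density}, every $z\in\Z^n$ with $z\cdot\nu>t_*+r_0$ is in $\PP$, and every $z\in\Z^n$ with $z\cdot\nu<t_*-r_0$ is in $\MM$. Now \eqref{planelike} follows from Lemma \ref{lm:decay}.
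\end{proof}

For the corollary we need two classical results. The first is the local form of the Modica--Mortola theorem \cite{Mo}. Let $\epsilon_j\to0$ and $g_j:\R^n\to[-1,1]$. Suppose that on each ball $B$ the energies
\[
\int_B\Big(\frac{\epsilon_j}{2}\,|\nabla g_j|^2+\frac{W_0(g_j)}{\epsilon_j}\Big)\,dx
\]
are bounded, and minimal up to an error $o(1)$ among functions with the same boundary values. Then a subsequence converges in $L^1_{\rm loc}$ to $1_E-1_{\R^n\setminus E}$, where $E$ locally minimizes the perimeter. The second is that, for $n\le7$, such a set is empty, the whole space or a half-space \cite[Chapter 17]{Gi}.

\begin{proof}[Proof of Corollary \ref{coro:low}]
Fix $\varepsilon\le\varepsilon_0$ with $C_0/|\log\varepsilon|\le\delta$. We claim that, if $\sigma_0$ is small, each nonconstant minimizer is $\varepsilon/2$-flat in $B_R$ in some direction $\nu_R$, for all sufficiently large $R$. Granted this, we take $R_k\to\infty$ such that $\nu_{R_k}\to\nu$. Then $u$ is $\varepsilon$-flat in $B_{R_k}$ in the direction $\nu$ for $k$ large, and Theorem \ref{teo:cone} applies.

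If the claim is false, it fails for nonconstant minimizers $u_j$ in media with $\sigma_0=1/j$, each time at arbitrarily large radii. Every $u_j$ vanishes at some point $x_j$. Indeed, if for instance $u_j>0$, then $\MM=\emptyset$, so $\PP=\Z^n$ by Lemma \ref{lm:density} and $u_j\equiv1$ by Lemma \ref{lm:decay}. We choose a radius $R_j\ge j\,(1+|x_j|)$ at which the claim fails.

By Lemma \ref{lm:density}(i) and the assumptions on the media, the functions $g_j=u_j(R_j\,\cdot)$ satisfy the conditions above with $\epsilon_j=1/R_j$. Let $E$ be the limit set along a subsequence. By Lemma \ref{lm:density}(ii) at $x_j$, both $E$ and its complement have positive measure in every ball centered at the origin. So $E$ is a half-space with $0\in\partial E$. As in the proof of Theorem \ref{teo:main}, it follows that $u_j$ is $\varepsilon/2$-flat in $B_{R_j}$ for $j$ large, a contradiction.
\end{proof}

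\end{document}
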